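# Small sets detect local compactness in every Polish group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every non-locally compact Polish group contains continuum many pairwise disjoint closed sets, each containing a translate of every compact set. Solecki proved this in 1996 for groups with a two-sided invariant metric. It follows that, among all Polish groups, local compactness is equivalent to the countable chain condition for Haar null sets, and also to the equality of the meager and Haar meager ideals. We also answer questions of Rosendal and of Miller and Steprāns, and prove the Hrušák–Zindulka conjecture on the Galvin–Mycielski–Solovay theorem. We answer a question of Darji by constructing an uncountable Polish group that is not the union of a Haar null set and a meager set. Finally, we solve the problem of Banakh and Jabłońska on large Borel subspaces of separable Banach spaces.

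## 1. Introduction

Let $G$ be a Polish group. A Borel set $B\subseteq G$ is *Haar null* if some Borel probability measure vanishes on all sets $gBh$ with $g,h\in G$. It is *Haar meager* if there is a continuous map $f$ from a nonempty compact metric space $K$ to $G$ such that every $f^{-1}(gBh)$ is meager in $K$. Subsets of such sets receive the same names.

Both families are $\sigma$-ideals, and Haar meager sets are meager. In locally compact groups they are exactly the sets of Haar measure zero and the meager sets, respectively. See [EN] for these facts.

Banakh and Jabłońska [BJ] showed that one classical theorem on small sets in locally compact groups fails in $\mathbb R^\omega$. The general question is which such theorems *characterize* local compactness. The following were the best general results I know of.

1. **The countable chain condition.** Christensen asked whether every disjoint family of measurable non-Haar-null sets is countable. Dougherty gave the first counterexamples. Solecki [S] showed that the condition fails in every non-locally compact Polish group with a two-sided invariant metric.

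2. **Meager versus Haar meager.** These ideals differ in non-locally compact Polish groups that are abelian [D2] or, more generally, have a two-sided invariant metric [EN].

3. **o-boundedness.** A group is *o-bounded* if for all identity neighbourhoods $V_0,V_1,\dots$ there are finite sets $E_n$ with $G=\bigcup_nE_nV_n$. Rosendal [R, Problem 3.3] asked whether o-bounded Polish groups are locally compact. This was known for groups with a complete left-invariant metric [R, Proposition 3.4].

4. **Covering by translates.** Let $\operatorname{cov}_G$ be the least number of left translates of a single closed nowhere dense set that can cover $G$. Let $\operatorname{cov}(\mathcal M)$ be the least number of meager sets covering $\mathbb R$. Miller and Steprāns [MS] proved $\operatorname{cov}_G=\operatorname{cov}(\mathcal M)$ for several groups and asked whether it holds for all non-locally compact Polish groups. Dobrowolski and Marciszewski [DM] proved it for those with a complete left-invariant metric.

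5. **The Galvin–Mycielski–Solovay theorem.** A set $X\subseteq G$ has *strong measure zero* if for all identity neighbourhoods $U_0,U_1,\dots$ there are $g_n$ with $X\subseteq\bigcup_n g_nU_n$. By results of Fremlin and Kysiak, in locally compact Polish groups this is equivalent to $XM\ne G$ for every meager $M$. Hrušák and Zindulka [HZi] conjectured that under the Continuum Hypothesis (CH) the equivalence fails in every other Polish group. Hrušák and Zapletal [HZa] proved this for groups with a two-sided invariant metric and for closed subgroups of $S_\infty$.

We settle all five questions for arbitrary Polish groups.

**Theorem A.** *For a Polish group $G$ the following are equivalent.*

- (a) *$G$ is not locally compact.*
- (b) *There are a closed set $F\subseteq G$ and a continuous map $\varphi:F\to\omega^\omega$ such that each fibre $\varphi^{-1}(x)$, $x\in\omega^\omega$, contains a left translate of every compact subset of $G$.*
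- (c) *There are uncountably many pairwise disjoint Borel sets that are not Haar null.*
- (d) *Some closed nowhere dense set is not Haar meager.*
- (e) *$G$ is not o-bounded.*

**Theorem B.** *Let $G$ be a non-locally compact Polish group.*

1. *$\operatorname{cov}_G=\operatorname{cov}(\mathcal M)$.*
2. *Under CH, $G=XM$ for some strong measure zero set $X$ and some closed nowhere dense set $M$.*

Darji [D1] asked whether every uncountable Polish group is the union of a Haar null set and a meager set. This holds for locally compact groups, for groups with a two-sided invariant metric, and for many other groups [CK, EN]. In general it is false.

**Theorem C.** *There is an uncountable closed subgroup $G$ of $S_\infty$ in which every comeager set contains a two-sided translate of every compact set. Every Haar null subset of $G$ is meager.*

In this group a countable dense set lies in no Haar null $G_\delta$ set. Thus Theorem C answers both Questions 5.5 and 5.6 of Elekes and Vidnyánszky [EV].

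Finally, every nonopen analytic subgroup of a locally compact group is covered by countably many closed sets of Haar measure zero. This is due to Laczkovich for $\mathbb R$; see [BJ, Theorem 1] for the general statement. Counterexamples were known in $\mathbb Z^\omega$ [BGJS] and, among linear subspaces, in $\mathbb R^\omega$ [BJ]. Problem 2 of [BJ] asks for such a subspace in every infinite-dimensional Banach space. Since Haar meager sets are defined in Polish groups, we take the spaces to be separable.

**Theorem D.** *Every non-locally compact abelian Polish group contains a meager Borel subgroup that is not covered by countably many closed Haar meager sets. In an infinite-dimensional real Polish vector space, this subgroup can be taken to be a linear subspace.*

Closed Haar null sets are Haar meager, so Laczkovich's property characterizes local compactness among abelian Polish groups.

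### Conventions

A *neighbourhood* is a symmetric open neighbourhood of the identity. A set or sequence is *$V$-separated* if $x^{-1}y\notin V$ for any two of its terms. If $V_1^2\subseteq V$, a left translate of $V_1$ contains at most one such term.

We use the following observation.

> **(∗)** A set containing a two-sided translate of every compact set is neither Haar null nor Haar meager.

To see this, apply the hypothesis to a compact set of positive measure, or to $f(K)$.

In Sections 2–5, $G$ is a non-locally compact Polish group, $Q\subseteq G$ is countable and dense, and $\mathcal W$ is a countable base of neighbourhoods.

## 2. A branching lemma

Fix a compatible left-invariant metric $\rho$, and put $\rho'(x,y)=\rho(x^{-1},y^{-1})$. Then $\rho'$ is right-invariant, and $\rho+\rho'$ is complete [BK, Corollary 1.2.2].

A $\rho$-totally bounded neighbourhood, being symmetric, would be totally bounded for $\rho+\rho'$ and hence relatively compact. Therefore:

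> **(1)** Every neighbourhood contains an infinite $V$-separated set, for some neighbourhood $V$.

The next lemma replaces the invariant metric used in earlier work. The point is that $W^*$ does not depend on $\varepsilon$, and $U$ does not depend on $i$.

**Lemma 1.** *There is a compatible complete metric $d$ on $G$ such that each neighbourhood $W$ has an associated neighbourhood $W^*$ with the following property. For all $g\in G$ and $\varepsilon>0$, there are a neighbourhood $U$ and a $W^*$-separated sequence $(g_i)_{i\in\omega}$ with*
$$g_iU\subseteq gW,\qquad \operatorname{diam}_d(g_iU)<\varepsilon\qquad(i\in\omega).$$

*Proof.* Choose a neighbourhood $W_1$ with $W_1^2\subseteq W$.

Suppose first that $\rho$ is complete, and let $d=\rho$. By (1), choose $W^*$ and a $W^*$-separated sequence $(w_i)$ in $W_1$. Take $g_i=gw_i$ and any $U\subseteq W_1$ of diameter less than $\varepsilon$.

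Now suppose that $\rho$ is incomplete, and let $d=\rho+\rho'$. Take a $\rho$-Cauchy sequence $(y_k)$ with no limit. After dropping finitely many terms and translating on the left, it lies in $W_1$. Put $w_k=y_k^{-1}\in W_1$.

No subsequence of $(w_k)$ is $\rho$-Cauchy. Otherwise a subsequence of $(y_k)$ would be $d$-Cauchy, and $(y_k)$ would converge. Passing to a subsequence, we may therefore assume that $(w_k)$ is $W^*$-separated for some $W^*$.

Given $g$ and $\varepsilon$, choose successively:

- a neighbourhood $N$ with $\operatorname{diam}_{\rho'}(gN^2)<\varepsilon/2$;
- an index $l$ with $w_kw_l^{-1}=y_k^{-1}y_l\in N$ for all $k\ge l$;
- a neighbourhood $U\subseteq W_1$ with $\operatorname{diam}_\rho U<\varepsilon/2$ and $w_lUw_l^{-1}\subseteq N$.

For $k\ge l$, the set $gw_kU$ lies in $gW$ and has $\rho$-diameter less than $\varepsilon/2$. It also lies in $gN^2w_l$, so its $\rho'$-diameter is less than $\varepsilon/2$. Take $g_i=gw_{l+i}$. ∎

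Fix $d$ and the assignment $W\mapsto W^*$.

## 3. Disjoint sets containing translates of all compact sets

We prove (a)⇒(b) of Theorem A. Following the idea of [S], we record approximations to a compact set along the branches of a tree. For the first level we need a known lemma of Solecki and Uspenskij, whose proof we include.

**Lemma 2.** *There is a neighbourhood $V_0$ such that $G\ne EV_0D$ for all finite $E,D\subseteq G$.*

*Proof.* Choose $V_0$ so that $G$ contains an infinite $V_0^4$-separated set. Then $G\ne EV_0^2$ for every finite $E$.

Suppose $G=EV_0D$ with $E,D$ finite and $|D|$ least possible. Take $a\in D$ and $x\notin EV_0^2$. The set $xV_0a$ misses $EV_0a$, so it lies in $EV_0(D\setminus\{a\})$. Hence
$$G=(E\cup Ex^{-1}E)\,V_0\,(D\setminus\{a\}),$$
a contradiction. ∎

Call a set *$V$-small* if it contains no infinite $V$-separated set. Subsets, left translates and finite unions of $V$-small sets are $V$-small.

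Fix a countable base $\mathcal B$ of $G$ that is closed under finite unions. Call $B\in\mathcal B$ *$V$-narrow* if $BNB^{-1}$ is $V$-small for some neighbourhood $N$.

**Lemma 3.** *For every neighbourhood $V$, every compact set $C$ lies in a $V$-narrow set.*

*Proof.* Take $V_1$ with $V_1^4\subseteq V$. By compactness, choose $N$ with $cN^3c^{-1}\subseteq V_1$ for all $c\in C$. Choose $B\in\mathcal B$ with $C\subseteq B\subseteq CN$. For some finite $E$,
$$BNB^{-1}\subseteq CN^3C^{-1}\subseteq CC^{-1}V_1\subseteq EV_1^2,$$
and the last set is $V$-small. ∎

A family of sets is *discrete* if every point lies in an open set meeting at most one member. If $N$ is a neighbourhood and $S_j\cap S_iN=\emptyset$ for all $i<j$, then the closures of the $S_i$ form a discrete family.

**The tree.** A *label* is a triple $(W,B,m)$, where $W\in\mathcal W$, the set $B\in\mathcal B$ is $W^*$-narrow, and $m\in\omega$. There are countably many labels. To each nonempty $s\in\omega^{<\omega}$ we assign an element $g_s$, an open set $A_s$ and a label $(W_s,B_s,m_s)$. We write $si$ for $s$ followed by $i$.

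For the first level, take $V$ with $V^3\subseteq V_0$. Enumerate as $(D_i,(W_i,B_i,m_i))_{i\in\omega}$ all pairs consisting of a finite subset of $Q$ and a label. Put $A_i=D_iV$. By Lemma 2, choose recursively
$$g_j\notin\bigcup_{i<j}g_iD_iV^3D_j^{-1}.$$
Then $g_jA_j\cap g_iA_iV=\emptyset$ for $i<j$.

Suppose the data at a nonempty $s$ are defined. Lemma 1, applied to $W_s$, $g_s$ and $2^{-|s|}$, gives a neighbourhood $U_s$ and a $W_s^*$-separated sequence. Choose $N$ so that $B_sNB_s^{-1}$ is $W_s^*$-small. Each left translate of this set contains only finitely many terms of the sequence. Hence there is a subsequence $(g_{si})_{i\in\omega}$ with
$$g_{sj}\notin g_{si}B_sNB_s^{-1}\qquad(i<j).$$
Put $A_{si}=B_s$. Let the labels of the nodes $si$ run through all labels $(W,B,m)$ with $\overline W\subseteq U_s$.

Write $P_s=\overline{g_sA_s}$. The construction gives:

> **(2)** For every $s$, including the empty sequence, the family $(P_{si})_{i\in\omega}$ is discrete.
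>
> **(3)** For nonempty $s$, the set $g_{si}\overline{W_{si}}$ lies in $g_sW_s$ and has $d$-diameter less than $2^{-|s|}$.

**The map.** Put $\widetilde P_s=\bigcap_{1\le k\le|s|}P_{s|k}$. By (2) and induction, the closed sets $\widetilde P_s$ with $|s|=n$ form a discrete family. Therefore
$$F=\bigcap_{n\ge1}\ \bigcup_{|s|=n}\widetilde P_s$$
is closed. Each $y\in F$ determines a unique $z\in\omega^\omega$ with $y\in P_{z|n}$ for all $n\ge1$, and $z$ depends continuously on $y$. Define
$$\varphi(y)(n)=m_{z|(n+1)}.$$

**The fibres.** Let $C$ be compact and $x\in\omega^\omega$. For any open $A\supseteq C$, any neighbourhood $U$ and any $m$, there is a label $(W,B,m)$ with
$$\overline W\subseteq U,\qquad WC\subseteq A,\qquad C\subseteq B.$$
Indeed, first choose $W$ by compactness, and then choose $B$ by Lemma 3.

We have $C\subseteq DV$ for some finite $D\subseteq Q$. Since $A_{si}=B_s$, we can choose $z\in\omega^\omega$ recursively so that each $s=z|(n+1)$ satisfies
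$$W_sC\subseteq A_s,\qquad C\subseteq B_s,\qquad m_s=x(n).$$
By (3) and completeness, some $g$ belongs to $g_sW_s$ for all these $s$. Then $gC\subseteq g_sW_sC\subseteq P_s$ for all of them. Hence $gC\subseteq\varphi^{-1}(x)$, which proves (b).

By (∗), (b) implies (c). It also implies (d), because only countably many of the disjoint closed fibres can have nonempty interior.

Conversely, (c), (d) and (e) all fail in a locally compact Polish group. There Haar measure is $\sigma$-finite, meager sets are Haar meager, and the group is $\sigma$-compact, hence o-bounded. It remains to prove (a)⇒(e).

## 4. o-boundedness and covering by translates

Choose a decreasing base of neighbourhoods $(W_n)$ with $W_0=G$ and $W_{n+1}^4\subseteq W_n^*$. We build a new tree, starting with $g_\emptyset=1$ and $n_\emptyset=0$.

Given $g_s$ and $n_s$, apply Lemma 1 to $W_{n_s}$, $g_s$ and $2^{-|s|}$. This gives $U$ and a $W_{n_s}^*$-separated sequence $(g_{si})_i$. Choose $N_s>n_s$ with $\overline{W_{N_s}}\subseteq U$, and put $n_{si}=N_s$ for every $i$.

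For $z\in\omega^\omega$, let $x_z$ be the unique point common to the sets $g_sW_{n_s}$ along $z$.

Let $(E_k)_{k\in\omega}$ be finite subsets of $G$. Call $i$ *bad at $s$* if $g_{si}W_{N_s}$ meets $E_kW_{k+1}$ for some $k$ with $n_s\le k<N_s$. In that case $g_{si}\in E_kW_{n_s+1}^2$. A left translate of $W_{n_s+1}^2$ contains at most one $g_{si}$. Thus:

> **(4)** At most $\sum_{k<N_s}|E_k|$ indices are bad at $s$.

Along any branch, the intervals $[n_s,N_s)$ cover $\omega$. Thus:

> **(5)** If for every $n$ the index $z(n)$ is not bad at $z|n$, then $x_z\notin\bigcup_kE_kW_{k+1}$.

By (4), such a branch always exists. So $G$ is not o-bounded, and Theorem A is proved. ∎

**Proof of Theorem B(1).** We have $\operatorname{cov}_G\ge\operatorname{cov}(\mathcal M)$ because $G$ is a Polish space without isolated points.

For the converse we use, as in [MS], the following standard fact [BaJu, Lemma 2.4.2]. For a countably infinite set $I$, there is $\mathcal F\subseteq\omega^I$ of size $\operatorname{cov}(\mathcal M)$ such that every $e\in\omega^I$ differs at every coordinate from some member of $\mathcal F$.

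Take $I=\{(s,j):s\in\omega^{<\omega},\ j<N_s\}$ and fix bijections $c_s:\omega^{N_s}\to\omega$. For $f\in\mathcal F$, define
$$\hat f(s)=c_s\big((f(s,j))_{j<N_s}\big),\qquad z_f(n)=\hat f(z_f|n).$$
Enumerate $Q=\{q_k:k\in\omega\}$. The set $M=G\setminus\bigcup_kq_kW_{k+1}$ is closed and nowhere dense.

Let $y\in G$ and put $E_k=\{yq_k\}$. By (4), there are tuples $\tau_{s,j}\in\omega^{N_s}$, for $j<N_s$, whose images under $c_s$ include all indices bad at $s$. Choose $f\in\mathcal F$ with $f(s,j)\ne\tau_{s,j}(j)$ for all $(s,j)\in I$.

Then $\hat f(s)$ is never bad at $s$. By (5), $y^{-1}x_{z_f}\in M$. Hence $G=\bigcup_{f\in\mathcal F}x_{z_f}M^{-1}$. ∎

## 5. The Galvin–Mycielski–Solovay theorem

We construct a nowhere dense set with the property (6) below. The idea of deducing Theorem B(2) from such a set comes from [HWZ, HZa].

Call $D\subseteq G$ *rich* if there is a neighbourhood $W$ such that, for every neighbourhood $U$, the set $DU$ contains a right translate of $W$.

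**Lemma 4.** *Every nonempty open set $O$ contains a rich set that is closed and nowhere dense in $G$.*

*Proof.* Choose $o\in O$ and a neighbourhood $N$ with $N^2o\subseteq O$. By (1) and inversion, there are points $x_k\in No$ and a neighbourhood $W\subseteq N$ with $x_kx_l^{-1}\notin W^4$ for $k\ne l$. The sets $Wx_k$ lie in $O$. They form a discrete family, since each $Wy$ meets at most one of them.

Enumerate $\mathcal W=\{U_k:k\in\omega\}$, and let $D_k$ be a maximal $U_k$-separated subset of $Wx_k$. Then $Wx_k\subseteq D_kU_k$, so $\bigcup_kD_k$ is rich. This union is closed and discrete. It is nowhere dense because $G$ has no isolated points. ∎

Let $(O_n)$ be a base of nonempty open sets. We recursively choose closed nowhere dense sets $R_n$ and nonempty open sets $H_n\subseteq O_n$. If $O_n\setminus\bigcup_{i<n}\overline{H_i}$ is nonempty, take a rich $R_n$ inside it by Lemma 4. Otherwise put $R_n=\emptyset$. Then choose $H_n$ with closure disjoint from $R_0\cup\dots\cup R_n$.

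Put $M=\overline{\bigcup_nR_n}$. This set is nonempty. It is nowhere dense because it misses every $H_n$.

If $O_n$ meets $M$, then it meets some $R_m$. The set $R_m$ misses every $\overline{H_i}$, so $R_n$ was chosen rich. Thus $O_n\cap M$ is rich whenever it is nonempty. We deduce:

> **(6)** For every sequence $(U_n)$ of neighbourhoods there are $g_n\in G$ such that, with $T=\bigcup_ng_nU_n$, the set $gT\cap M$ is dense in $M$ for every $g\in G$.

For each basic $O$ meeting $M$, let $W_O$ witness that $O\cap M$ is rich. Give each pair $(O,q)$, with $q\in Q$, its own index $n$. Choose $x$ with $W_Ox\subseteq(O\cap M)U_n$, and put $g_n=q^{-1}x$.

Given $g$ and $O$, choose $q\in Q$ with $g\in W_Oq$. For the corresponding $n$ we have $gg_n\in(O\cap M)U_n$. So $gg_nU_n$ meets $O\cap M$, proving (6).

**Proof of Theorem B(2).** Assume CH. Enumerate $G=\{h_\alpha:\alpha<\omega_1\}$. Enumerate all sequences from $\mathcal W$ in order type $\omega_1$, and let $T_\alpha$ be the open set given by (6) for the $\alpha$-th sequence. By the Baire category theorem in $h_\alpha^{-1}M$, choose
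$$x_\alpha\in h_\alpha^{-1}M\cap\bigcap_{\beta\le\alpha}T_\beta.$$
Put $X=\{x_\alpha:\alpha<\omega_1\}$. Since $h_\alpha^{-1}\in x_\alpha M^{-1}$, we have $G=XM^{-1}$.

Given a sequence $(U_n)$ from $\mathcal W$, let $T_\beta$ correspond to $(U_{2n})$. The set $X\setminus T_\beta$ is countable, so it can be covered using one translate of each $U_{2n+1}$. Thus $X$ has strong measure zero. ∎

## 6. A group in which Haar null sets are meager

Let $G$ be the group of increasing piecewise linear bijections of $[0,\infty)$ with rational slopes, rational breakpoints, and finitely many breakpoints in each bounded interval. For $a>0$, let $U_a$ be the subgroup fixing $[0,a]$ pointwise.

Since $fU_af^{-1}=U_{f(a)}$, these subgroups form a base at the identity for a nondiscrete Hausdorff group topology. The coset $fU_a$ consists of the maps agreeing with $f$ on $[0,a]$. Each $U_a$ has countable index, so $G$ is second countable.

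If both $f_k$ and $f_k^{-1}$ stabilize on every bounded interval, their limits are mutually inverse elements of $G$. Thus $G$ is complete in its two-sided uniformity, and is an uncountable Polish group. Having a base of open subgroups, it is isomorphic to a closed subgroup of $S_\infty$ [BK, Theorem 1.5.1].

The members of a compact subset of $G$ have only finitely many restrictions to each bounded interval.

**Lemma 5.** *If $C\subseteq G$ is compact and $O\subseteq G$ is dense and open, then $\{(g,h):gCh\subseteq O\}$ is dense and open in $G^2$.*

*Proof.* Openness follows from compactness. For density, assume $C\ne\emptyset$ and fix $g_0,h_0\in G$ and positive rationals $q_0,a_0$. We seek $g\in g_0U_{q_0}$ and $h\in h_0U_{a_0}$ with $gCh\subseteq O$.

Increase $a_0$ so that $p_0=h_0(a_0)$ satisfies $c(p_0)\ge q_0$ for all $c\in C$. This is possible because $\{c^{-1}(q_0):c\in C\}$ is finite.

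Choose $c_1,\dots,c_m\in C$ representing all restrictions of members of $C$ to $[0,p_0+1]$. These maps are affine just to the right of $p_0$. After reordering them, there is therefore $\delta\in(0,1)$ such that
$$c_1\le c_2\le\dots\le c_m\quad\text{on }[p_0,p_0+\delta].\tag{7}$$

We treat the $c_i$ in this order. Before step $i$ we have $g_{i-1},h_{i-1},q_{i-1}$ and a rational $a_{i-1}$ satisfying
$$p_{i-1}:=h_{i-1}(a_{i-1})\in[p_0,p_0+\delta),\qquad q_{i-1}\le c_i(p_{i-1}).\tag{8}$$

Since $O$ is dense, some $f_i\in O$ agrees with $g_{i-1}c_ih_{i-1}$ on $[0,a_{i-1}]$. Choose a rational $a_i>a_{i-1}$ with $f_iU_{a_i}\subseteq O$.

Let $h_i$ agree with $h_{i-1}$ on $[0,a_{i-1}]$ and be affine afterwards. Take its slope there to be a positive rational so small that $p_i:=h_i(a_i)<p_0+\delta$. Put
$$g_i=f_ih_i^{-1}c_i^{-1},\qquad q_i=c_i(p_i)\ge q_{i-1}.$$
Then $g_i$ agrees with $g_{i-1}$ on $[0,c_i(p_{i-1})]$, and hence on $[0,q_{i-1}]$. If $i<m$, then (7) gives $q_i\le c_{i+1}(p_i)$. So (8) holds at the next step.

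Set $g=g_m$ and $h=h_m$. For every $i\le m$, the map $g$ agrees with $g_i$ on $[0,q_i]$, and $h$ agrees with $h_i$ on $[0,a_i]$. In particular, $g\in g_0U_{q_0}$ and $h\in h_0U_{a_0}$.

Any $c\in C$ agrees with some $c_i$ on $[0,p_0+1]\supseteq[0,p_i]$. On $[0,a_i]$ we then have $gch=g_ic_ih_i=f_i$. Hence $gch\in O$. ∎

**Proof of Theorem C.** By Lemma 5 and the Baire category theorem in $G^2$, every comeager set contains a two-sided translate of every compact set. By (∗), no comeager set is Haar null.

If $B$ is Borel and nonmeager, it is comeager in some nonempty open set. So countably many translates of $B$ have comeager union. Therefore $B$ is not Haar null. ∎

## 7. Large Borel subgroups and subspaces

We prove both parts of Theorem D together. Building a generating set from mutually independent large sets is the strategy of [BGJS, BJ]. Here we carry it out without coordinates.

Let $X$ be a non-locally compact abelian Polish group and $R=\mathbb Z$, or an infinite-dimensional Polish vector space and $R=\mathbb R$. Fix a complete invariant metric. Write $\|x\|$ for the distance from $x$ to $0$, and $B(r)$ for the open ball of radius $r$ about $0$.

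Let $R_0$ be the set of $\lambda\in R$ such that $\lambda B(r)$ is totally bounded for some $r>0$. It is an additive subgroup not containing $1$, and it equals $\{0\}$ in the vector space case.

For $\lambda\in R_0$, the set $\lambda X$ is covered by countably many compact sets. Hence some $\sigma$-compact subgroup $S$ contains all these sets $\lambda X$. In the vector space case take $S=\{0\}$. Write $S=\bigcup_{n\ge1}S_n$ with $S_n$ nonempty, compact and increasing. Define compact sets
$$\Lambda_n=\{\lambda\in R\setminus R_0:1/n\le|\lambda|\le n\}.$$

**Lemma 6.** *For all $n\ge1$ and $r>0$ there is $\delta>0$ with the following property. For every compact $Y\subseteq X$, some $x\in B(r)$ satisfies $\operatorname{dist}(\lambda x,Y)\ge\delta$ for all $\lambda\in\Lambda_n$.*

*Proof.* In the vector space case, $B(r)$ is not totally bounded. Choose $\eta>0$ such that $B(r)\not\subseteq Y'+B(\eta)$ for every compact $Y'$. Choose $\delta$ with $\Lambda_nB(\delta)\subseteq B(\eta)$. Since $\Lambda_n$ is closed under reciprocals, any $x\in B(r)\setminus(\Lambda_nY+B(\eta))$ works.

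In the group case, call a sequence *separated* if its pairwise distances have a positive lower bound. We show by induction on the finite set $\Lambda\subseteq\mathbb Z\setminus R_0$ that every ball $B(r)$ contains a sequence $(x_i)$ with $(\lambda x_i)$ separated for each $\lambda\in\Lambda$. The empty case is trivial.

Suppose $(x_i)$ in $B(r/2)$ works for $\Lambda$, with lower bound $\eta$, and let $\mu\notin R_0$. If $(\mu x_i)$ has a separated subsequence, pass to it. Otherwise pass to a subsequence on which it is Cauchy. Choose $y_i\in B(r/2)$ so that $(\mu y_i)$ is separated and $\|\lambda y_i\|<\eta/4$ for all $\lambda\in\Lambda$. A tail of $(x_i+y_i)$ then works for $\Lambda\cup\{\mu\}$.

Apply this to $\Lambda_n$, with resulting lower bound $\eta$. For each $\lambda\in\Lambda_n$, only finitely many $\lambda x_i$ lie within $\eta/3$ of a given compact set. Take $\delta=\eta/3$. ∎

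**The generating set.** Put $r_1=1$. Given $r_n$, take $\delta_n$ from Lemma 6 for $n$ and $r_n$. Choose $0<\varepsilon_n<r_n$ such that
$$\|\lambda e\|<\delta_n/(2n)\quad\text{whenever }\lambda\in\Lambda_n\text{ and }\|e\|\le4\varepsilon_n.$$
Put $r_{n+1}=\varepsilon_n/3$. Then $\varepsilon_n$ decreases to $0$, and $\sum_{m>n}r_m<\varepsilon_n$.

Choose increasing finite sets $Z_k\ni0$, for $k\ge1$, with dense union. For each $n$ we recursively choose $x_{n,k}\in B(r_n)$ and put $E_{n,k}=x_{n,k}+Z_k$. By Lemma 6, we can require that each $\lambda x_{n,k}$, for $\lambda\in\Lambda_n$, has distance at least $\delta_n$ from the compact set
$$Z_n-S_n-\Lambda_nZ_k-\sum_{l<k}(\Lambda_n\cup\{0\})E_{n,l}.$$

Suppose $1\le m\le n$, the indices $k_1,\dots,k_m$ are distinct, and $\operatorname{dist}(p_i,E_{n,k_i})\le4\varepsilon_n$. Then for $\sigma\in S_n$ and $\lambda_i\in\Lambda_n$,
$$\operatorname{dist}\Big(\sigma+\sum_{i=1}^m\lambda_ip_i,\ Z_n\Big)\ge\delta_n/2.\tag{9}$$
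Indeed, replacing each $p_i$ by a nearest point of $E_{n,k_i}$ changes the sum by less than $\delta_n/2$. Now use the choice of $x_{n,k}$ for $k=\max_ik_i$.

List as $(O_k)$ all open balls with rational radii and centres in a countable dense set, each infinitely often. Let $P$ be the Borel set of points $p$ with the following property: for every $\eta>0$ and all sufficiently large $n$, there is $k$ with
$$p\in O_k,\qquad\operatorname{diam}O_k<\eta,\qquad\operatorname{dist}(p,E_{n,k})\le4\varepsilon_n.\tag{10}$$
Let $H$ be the sum of $S$ and the $R$-linear span of $P$.

**$H$ is meager and Borel.** The set
$$M=\{y:\operatorname{dist}(y,Z_n)\ge\delta_n/2\text{ for all sufficiently large }n\}$$
is $F_\sigma$ and misses the dense set $\bigcup_nZ_n$. So it is meager, and $0\notin M$.

Let $p_1,\dots,p_m\in P$ be distinct, with $m\ge1$. If $\eta$ is smaller than their mutual distances, their indices $k$ in (10) are distinct. Thus (9) gives
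$$\sigma+\sum_{i=1}^m\lambda_ip_i\in M\qquad(\sigma\in S,\ \lambda_i\in R\setminus R_0).\tag{11}$$
Terms with coefficients in $R_0$ belong to $S$. Hence $H\subseteq S\cup M$, which is meager.

Let $T$ be a set of representatives of the nonzero cosets of $R_0$ in $R$, and fix a Borel linear order on $X$. Each element of $H$ has a representation
$$\sigma+\sum_{i=1}^m\lambda_ip_i,\qquad m\ge0,\quad\sigma\in S,\quad\lambda_i\in T,\quad p_1<\dots<p_m\text{ in }P.$$
This representation is unique by (11), since $0\notin M$. So $H$ is an injective continuous image of a Borel set. It is Borel by the Lusin–Souslin theorem [K, 15.1].

**$P$ is not covered by closed Haar meager sets $L_1,L_2,\dots$.** If $L$ is Haar meager and $r>0$, there is a compact $C\subseteq B(r)$ no translate of which lies in $L$. To see this, take a witness $f:K\to X$ and a nonempty open $K'\subseteq K$ with $\operatorname{diam}f(\overline{K'})<r$. Since $K'$ is nonmeager, a translate of $f(\overline{K'})$ containing $0$ works.

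We construct integers $n_0<n_1<\cdots$ and nested closed balls $\Delta_j$ with centres $y_j$ and radii $2\varepsilon_{n_j}$. Start with $y_0=0$ and $n_0=1$.

At step $j$, write $y=y_{j-1}$ and $n=n_{j-1}$. Choose a compact $C\subseteq B(\varepsilon_n)$ with no translate in $L_j$. Choose a listed ball $O\supseteq\Delta_{j-1}$ of diameter at most $6\varepsilon_n$.

For $m=n+1,n+2,\dots$, choose $k_m$ with $O_{k_m}=O$, so large that every point of the compact set
$$y+C+\sum_{n<l<m}x_{l,k_l}$$
is within $\varepsilon_m$ of $Z_{k_m}$. Put $x=\sum_{m>n}x_{m,k_m}$ and choose $y_j\in(y+C+x)\setminus L_j$. Then
$$\|y_j-y\|<2\varepsilon_n,\qquad\operatorname{dist}(y_j,E_{m,k_m})\le2\varepsilon_m\quad(m>n).$$

Choose $n_j>n$ so large that $\Delta_j\subseteq\Delta_{j-1}\setminus L_j$. For $p\in\Delta_j$ and $n_{j-1}<m\le n_j$, we have
$$p\in O_{k_m},\qquad\operatorname{diam}O_{k_m}\le6\varepsilon_{n_{j-1}},\qquad\operatorname{dist}(p,E_{m,k_m})\le4\varepsilon_m.$$
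The common point of the balls $\Delta_j$ therefore belongs to $P\subseteq H$ and to no $L_j$. This proves Theorem D. ∎
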